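\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[a4paper,textwidth=425pt,textheight=650pt]{geometry}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introcor}[introtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\kf}{\mathfrak{k}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\uf}{\mathfrak{u}}
\newcommand{\wf}{\mathfrak{w}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Wc}{\mathcal{W}}
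\newcommand{\bs}{\backslash}
\newcommand{\e}{\epsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SL}{\operatorname{SL}}

\title[Equidistribution in an automorphic representation]{Equidistribution and subconvexity in an automorphic representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a compact quotient $\Gamma\bs G$, the sup-norm of an automorphic representation is dominated by a unitary Sobolev norm exactly when the order exceeds half the Gelfand--Kirillov dimension. This threshold is a convexity bound. It does not tell us where the mass of an automorphic vector lies.

For every lattice in a simple Lie group we prove that all vectors in a fixed cuspidal representation equidistribute at a polynomial rate in their frequency. More precisely, multiplication by a function, compressed to the representation, equals the mean of the function up to an operator of negative Sobolev order. The lattice need be neither cocompact nor arithmetic, the representation need be neither tempered nor generic, and the vectors may be localized at singular nilpotent orbits.

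As applications we obtain a pointwise Weyl law with a power saving for the automorphic functional, and a subconvex bound on every $K$-type, in arbitrary real rank. We also show that the $L^2$-norm on any nonempty open subset of $\Gamma\bs G$ is equivalent to the unitary norm.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An automorphic representation is both an abstract representation and a space of functions. Its Harish-Chandra module determines the unitary norm and the Sobolev norms built from it. Its realization by functions allows us to evaluate a vector at a point, or to measure its mass in a region. Bernstein and Reznikov \cite{BR} showed how much can be learned by comparing these two structures.

Let $G$ be a connected noncompact simple Lie group with finite center and Lie algebra $\gf$. Let $K$ be a maximal compact subgroup and $\Gamma<G$ a lattice. Give $X=\Gamma\bs G$ its invariant probability measure $\mu$. We fix an infinite-dimensional irreducible subrepresentation $(\pi,\Hc)$ of $L^2(X)$, with Harish-Chandra module $V$ and smooth vectors $V^\infty$. With $\Delta_K$ the nonnegative Laplacian of $K$, put
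\[
 D=(1+\Delta_K)^{1/2},\qquad q_s(v)=\|D^sv\|,\qquad d=\operatorname{GKdim}V .
\]
Here $\|\cdot\|$ is the norm of $L^2(X)$. Our standing assumption is that $V^\infty\subset L^r(X)$ for some $r>2$. In the terminology of \cite{BGKKS}, the realization is $(X,r)$-bounded. By the closed graph theorem there is then an order $s_0$ with
\begin{equation}\label{eq:Lr}
 \|v\|_{L^r(X)}\lesssim q_{s_0}(v)\qquad(v\in V^\infty).
\end{equation}
The assumption holds with $r=\infty$ on compact quotients and for cusp forms.

Bernstein, Ganguly, Kr\"otz, Kuit and Sayag \cite[\S8]{BGKKS}, extending \cite{BR}, show that on a compact quotient the sup-norm $p_{\rm aut}$ satisfies $p_{\rm aut}\lesssim q_s$ if and only if $s>d/2$. This leaves two possibilities open. Vectors of high frequency might concentrate on small subsets of $X$, and a single $K$-type might attain the exponent $d/2$. We exclude both, with a power saving.

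\subsection{The distribution of mass}

Where does the mass of a vector of high frequency lie? We write $\|f\|_{C^k}$ for the sum of the sup-norms of the derivatives of $f$ of order at most $k$ along a basis of $\gf$.

\begin{introtheorem}\label{thm:A}
There exist $\delta>0$ and $C>0$ such that
\[
 \Bigl|\int_X f\,v\,\overline w\,d\mu-\langle v,w\rangle\int_Xf\,d\mu\Bigr|
 \leq C\,\|f\|_{C^1}\,q_{-\delta}(v)\,q_{-\delta}(w)
\]
for all $v,w\in\Hc$ and all $f\in C^1(X)$ with $\|f\|_{C^1}<\infty$.
\end{introtheorem}

\begin{introcor}\label{cor:B}
\begin{enumerate}[(i)]
\item If unit vectors $v_j\in\Hc$ tend weakly to zero, then $|v_j|^2\mu$ converges weakly to $\mu$. In particular no mass escapes into the cusps.
\item For every nonempty open set $\Omega\subset X$, the norm $\|v\|_{L^2(\Omega)}$ on $\Hc$ is equivalent to the unitary norm.
\end{enumerate}
\end{introcor}

For weight vectors on a compact quotient of $\SL(2,\R)$, a polynomial rate is contained in the work of Charles and Lefeuvre \cite{CL} on magnetic Laplacians at the critical energy. In higher rank the closest result is due to Nelson and Venkatesh \cite{NV}. They work with a tempered representation on a compact quotient, and prove equidistribution on average over families of vectors localized on the regular nilpotent set. Their proof uses Ratner's theorem and gives no rate, and they draw attention to the problem of obtaining one. Polynomial forms of Ratner's theorem have been established in a number of cases \cite{LMW,Lin,LMY}. We do not use them, nor do we use measure classification or Hecke operators.

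\subsection{The automorphic functional}

Choose an orthonormal basis $(\phi_j)$ of $\Hc$ adapted to the $K$-types, with $D\phi_j=\lambda_j\phi_j$. The threshold $d/2$ expresses the bound $\sum_{\lambda_j\leq L}|\phi_j(x)|^2\lesssim_\e L^{d+\e}$. Can this be replaced by an asymptotic formula? For $\psi\in C_c^\infty(\gf)$ put
\[
 \pi_L(\psi)=\int_\gf\psi(Y)\,\pi(\exp(Y/L))\,dY .
\]

\begin{introtheorem}[Pointwise Weyl law]\label{thm:C}
There is $\delta>0$ such that the following hold as $L\to\infty$, uniformly for $x$ in compact subsets of $X$.
\begin{enumerate}[(i)]
\item With a constant $c_V>0$ that does not depend on the realization of $V$,
\[
 \sum_{\lambda_j\leq L}|\phi_j(x)|^2=c_VL^d+O(L^{d-\delta}).
\]
\item For every $\psi\in C_c^\infty(\gf)$,
\[
 \sum_j(\pi_L(\psi)\phi_j)(x)\,\overline{\phi_j(x)}=\tr\pi_L(\psi)+O_\psi(L^{d-\delta}).
\]
\end{enumerate}
\end{introtheorem}

By part (ii), the reproducing kernel of $\Hc$ has the same leading singularity at every point as the Harish-Chandra character. Subtracting two instances of part (i) gives the following.

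\begin{introcor}[Subconvexity]\label{cor:D}
There is $\delta>0$ such that for every compact set $\Omega\subset X$,
\[
 \sup_{x\in\Omega}|v(x)|\lesssim_\Omega(1+|\tau|)^{d/2-\delta}\,\|v\|
 \qquad(\tau\in\widehat K,\ v\in V[\tau]).
\]
\end{introcor}

Here $|\tau|$ is the length of the highest weight of $\tau$. For $\SL(2,\R)$ one has $d=1$, and Reznikov \cite{R} obtained the exponent $1/3+\e$ for Maass forms; see also \cite{ChL}. Corollary~\ref{cor:D} extends his power saving to all simple groups. In arithmetic settings, amplification gives power savings for minimal $K$-types of varying representations \cite{BHMM,BHMM2} and for Gan--Gross--Prasad periods \cite{Nel}. Our exponent $\delta$ comes from a compactness argument and is not computed. In particular we make no progress on Reznikov's conjectural exponent $\e$.

\subsection{The method}

A vector of high frequency decomposes into wave packets, each localized near a large multiple of a nilpotent element $e$. The Casimir equation makes the mass of a packet almost invariant under $\exp(\R e)$. This alone permits concentration on closed orbits of subgroups and in the cusps.

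We exploit the fact that a packet is the translate, by the diagonal subgroup attached to $e$, of a vector of lower frequency. Invariance under $\exp(\R e)$ implies that this translation creates no concentration. Hence any concentration can be followed down to lower frequencies. If the mass is also smooth along the nilpotent radical of the centralizer of $e$, then the translation destroys concentration. Finally we split a packet into two parts according to the size of the quantized equations of the orbit of $e$. The first part has the required smoothness. The second must move to a larger orbit as its frequency is lowered, and we conclude by induction on the orbit.

Several ingredients have antecedents. Invariance under the centralizer is the key observation of \cite{NV}. The use of submodular inequalities for boxes with several side lengths follows B\'enard and He \cite{BH}, and the quadratic correction in \eqref{eq:Phi} is modeled on the weights of \cite{EMM}. The last step, from high dimension to equidistribution, is in the spirit of \cite{Ven,LMW}. The splitting of a packet is a second microlocalization; compare \cite{AM}.

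\subsection{Structure of the paper}

In Section~\ref{sec:dens} we measure the concentration of a density on $X$ and study its behavior under diagonal translation (Proposition~\ref{prop:transport}).

In Section~\ref{sec:loc} we construct wave packets and attach a nilpotent orbit to each of them.

Section~\ref{sec:main} contains the induction on orbits and the proofs of Theorem~\ref{thm:A} and Corollary~\ref{cor:B}.

In Section~\ref{sec:weyl} we deduce Theorem~\ref{thm:C} and Corollary~\ref{cor:D}.

\section{Concentration of densities}\label{sec:dens}

This section involves only the action of $G$ on $(X,\mu)$. We put $n=\dim G$ and fix an $\Ad(K)$-invariant Euclidean norm on $\gf$.

\subsection{Asymptotic notation}

The proof of Theorem~\ref{thm:A} is by contradiction along a sequence. Until the end of Section~\ref{sec:main} we therefore work with a sequence $S=S_m\to\infty$ and a nonprincipal ultrafilter on $\N$. Vectors, functions, sets, and elements of $G$ or $\gf$ may depend on $m$. An assertion about them is required to hold for a set of $m$ in the ultrafilter. An object is \emph{fixed} if it does not depend on $m$. Exponents of $S$ and constants implied by $\lesssim$ and $O(\cdot)$ are always fixed.

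For $a\geq0$ let $\ord a\in[-\infty,\infty]$ be the ultralimit of $\log a/\log S$. We write $a\preceq b$ if $a\leq S^\e b$ for every fixed $\e>0$. A number or vector $a$ is \emph{negligible} if its norm has negative order.

\begin{lemma}[Selection]\label{lem:select}
Let $\nu$ be a finite measure and $\Omega$ a set such that $\nu(\Omega)$ is not negligible. Let $F_1,F_2,\ldots$ be nonnegative functions with $\int_\Omega F_j\,d\nu\preceq1$. Then there is $\Omega'\subset\Omega$ with $\nu(\Omega')\geq\nu(\Omega)/2$ and $\sup_{\Omega'}F_j\preceq1$ for every $j$.
\end{lemma}

\begin{proof}
Remove the sets on which $F_j>2^{j+1}\nu(\Omega)^{-1}\int_\Omega F_j\,d\nu$.
\end{proof}

\subsection{Shapes and the defect}

Let $E\subset\gf$ be bounded, open, convex and symmetric. Let $-s_1(E)\geq\dots\geq-s_n(E)$ be the orders of the semi-axes of its John ellipsoid. We assume them finite and put
\[
 s(E)=\sum_is_i(E)=-\ord|E|,\qquad [E]=\exp E,
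\]
where $|E|$ is the volume. Simultaneous diagonalization of two ellipsoids gives
\begin{equation}\label{eq:modular}
\begin{gathered}
 s(E+E')+s(E\cap E')=s(E)+s(E'),\\
 E'\subset S^{s(E)-s(E+E')+\e}E\qquad(\e>0).
\end{gathered}
\end{equation}

We call $E$ a \emph{shape} if $s_n(E)<2s_1(E)$. This forces $s_1(E)>0$. The ball $B_b$ of radius $S^{-b}$ is a shape for every $b>0$. For $0<3\omega<b$, the \emph{window} $\Wc(b,\omega)$ consists of all $E$ with $|s_i(E)-b|\leq\omega$ for all $i$. Its members are shapes, and it is closed under sums and intersections.

For shapes the quadratic terms of the Campbell--Hausdorff formula can be absorbed. Thus $[E][E]\subset[3E]$ and $[E][E']\subset[2(E+E')]$, and $[E]$ has Haar measure comparable to $|E|$. A maximal family of disjoint translates of $[E/3]$ then shows that $[E']$ is covered by $O(|E+E'|/|E|)$ right translates of $[E]$. The same holds for left translates.

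A \emph{density} is a continuous function $\varrho\geq0$ on $X$ with $\int\varrho\,d\mu\preceq1$. We write $\varrho(\Omega)=\int_\Omega\varrho\,d\mu$, and call $\Omega$ \emph{heavy} if $\varrho(\Omega)$ is not negligible.

\begin{definition}
The \emph{defect} of $\varrho$ at the shape $E$ is
\[
 \df(\varrho,E)=\sup\{\gamma\geq0:\ \mu(\Omega[E])\preceq S^{-\gamma}\text{ for some heavy }\Omega\},
\]
with $\sup\varnothing=0$. We abbreviate $\df(\varrho,b)=\df(\varrho,B_b)$.
\end{definition}

The covering property and the invariance of $\mu$ give
\begin{equation}\label{eq:lip}
 \df(\varrho,E)\leq\df(\varrho,E')+s(E)-s(E+E').
\end{equation}
In particular $\df(\varrho,b)$ is nondecreasing and Lipschitz in $b$. For the translate $\varrho^g(x)=\varrho(xg)$ we have
\begin{equation}\label{eq:translate}
 \df(\varrho^g,E)=\df(\varrho,\Ad(g^{-1})E)
\end{equation}
whenever both arguments are shapes. Hence $\df(\varrho^g,b)=\df(\varrho,b)$ if $\|\Ad g\|\preceq1$. Finally, if $\varrho\lesssim\varrho'+\varrho''$, then the defect of $\varrho$ is at most the larger of the defects of $\varrho'$ and $\varrho''$.

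\begin{lemma}[Supermodularity]\label{lem:super}
Let $E,E'$ lie in a common window. Suppose that $\Omega$ is heavy and that $\mu(\Omega[E])+\mu(\Omega[E'])\preceq S^{-\gamma}$. Then
\[
 2\gamma\leq\df(\varrho,E\cap E')+\df(\varrho,E+E').
\]
\end{lemma}

\begin{proof}
For a shape $F$ put $M_F(x)=\int_{[F]}\varrho(xg)\,dg$. Quotients with numerator $\varrho$ are read as zero where $\varrho$ vanishes. Cover $[3F]$ by $O(1)$ sets $g_j[F/3]$. For $g\in g_j[F/3]$ we have $g[F]\supset g_j[F/3]$. Therefore
\begin{equation}\label{eq:basic}
 \int_{[3F]}\frac{\varrho(yg)}{M_F(yg)}\,dg\lesssim1\qquad(y\in X).
\end{equation}
Restrict the integral to those $g\in[F]$ with $yg\in\Omega$, and integrate over $y$. This gives
\begin{equation}\label{eq:lowerM}
 \int_\Omega\frac{|F|}{M_F}\,\varrho\,d\mu\lesssim\mu(\Omega[F]).
\end{equation}
Conversely, let $\Omega_1=\{M_F\geq S^{\gamma_1}|F|\}$. Then $M_{3F}\geq S^{\gamma_1}|F|$ on $\Omega_1[F]$, so $\mu(\Omega_1[F])\preceq S^{-\gamma_1}$ by Markov's inequality. Thus
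\begin{equation}\label{eq:upperM}
 \{M_F\geq S^{\gamma_1}|F|\}\text{ is not heavy if }\gamma_1>\df(\varrho,F).
\end{equation}

Put $F=E\cap E'$ and $F'=C(E+E')$, with $C$ fixed and so large that $[E][E][E']\subset[F']$. We claim that
\begin{equation}\label{eq:mixed}
 \int_X\frac{M_EM_{E'}}{M_FM_{F'}}\,\varrho\,d\mu\lesssim\varrho(X).
\end{equation}
Write out $M_E$ and translate the variable in $X$. The left side becomes
\[
 \int_X\varrho(y)\int_{[E]}\frac{\varrho(yg)\,M_{E'}(yg)}{M_F(yg)\,M_{F'}(yg)}\,dg\,d\mu(y).
\]
For $g\in[E]$ we have $M_{F'}(yg)\geq M(y):=\int_{[E][E']}\varrho(yg')\,dg'$. After writing out $M_{E'}$, we bound the inner integral by
\[
 \frac1{M(y)}\int_{[E][E']}\varrho(yg')\int_{[E]\cap g'[E']}\frac{\varrho(yg)}{M_F(yg)}\,dg\,dg' .
\]
The set $[E]\cap g'[E']$ lies in a left translate of $[3F]$. So \eqref{eq:basic} proves \eqref{eq:mixed}.

Apply Lemma~\ref{lem:select} to \eqref{eq:mixed}, and to \eqref{eq:lowerM} for $E$ and $E'$. Since $|F||F'|\asymp|E||E'|$, there is a heavy subset of $\Omega$ on which
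\[
 S^{2\gamma}\preceq\frac{M_E}{|E|}\frac{M_{E'}}{|E'|}\preceq\frac{M_F}{|F|}\frac{M_{F'}}{|F'|}.
\]
By \eqref{eq:upperM} this forces $2\gamma\leq\df(\varrho,F)+\df(\varrho,F')$. The constant $C$ does not affect the defect, by \eqref{eq:lip}.
\end{proof}

Let $Y\in\gf$ be bounded and $\beta>0$. We say that $\varrho$ is \emph{$\beta$-stable along $Y$} if $|\int(Yf)\varrho\,d\mu|\preceq1$ for every $f$ with $\|f\|_{C^k}\preceq S^{k\beta}$ for all fixed $k\geq0$. Given $\Omega$, convolution produces such an $f$ with $\mathbf 1_\Omega\leq f\leq\mathbf 1_{\Omega[B_\beta]}$. Differentiating its translates along $Y$, we see that for heavy $\Omega$ there is a non-negligible $t_\Omega\leq1$ with
\begin{equation}\label{eq:stable}
 \varrho\bigl(\Omega[B_\beta]\exp(yY)\bigr)\geq\tfrac12\varrho(\Omega)\qquad(y\in\R,\ |y|\leq t_\Omega).
\end{equation}

\begin{lemma}[Enlargement]\label{lem:enlarge}
Let $E\in\Wc(b,\omega)$, and let $\varrho$ be $\beta$-stable along $Y$ for some $\beta>b+\omega$. Put $I=[-S^{-b},S^{-b}]$. Then $\df(\varrho,E)\leq\df(\varrho,E+IY)$.
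\end{lemma}

\begin{proof}
Let $\Omega$ be heavy with $\mu(\Omega[E])\preceq S^{-\gamma}$. Let $p(x)$ be the proportion of $y\in I$ for which $x\in\Omega[B_\beta]\exp(yY)$. By \eqref{eq:stable}, $\int p\varrho\,d\mu\geq\varrho(\Omega)/2$. So $\Omega'=\{p\geq\lambda\}$ is heavy, where $\lambda=\varrho(\Omega)/(4\varrho(X))$ is not negligible.

We have $[E+IY]\subset\exp(IY)[2E]$, and conjugation by $\exp(2IY)$ maps $[2E]$ into $[3E]$. Hence every point of $\Omega'[E+IY]$ lies in $\Omega[9E]\exp(yY)$ for a proportion at least $\lambda/2$ of the $y\in2I$. Markov's inequality gives
\[
 \mu(\Omega'[E+IY])\leq2\lambda^{-1}\mu(\Omega[9E])\preceq S^{-\gamma}.\qedhere
\]
\end{proof}

\subsection{Transport of the defect}

Fix an $\mathfrak{sl}_2$-triple $(e,h,e_-)$ in $\gf$. Let $\gf=\bigoplus_j\gf_j$ be the grading by $\ad h$, and let $\gf^e$ be the centralizer of $e$. Put
\[
 \uf=\gf^e\cap\bigoplus_{j>0}\gf_j,\qquad a_\tau=\exp(\tau(\log S)h),\qquad\varrho_\tau=\varrho^{a_\tau}.
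\]
In this subsection $(\wf,c)$ is one of the two pairs $(\R e,0)$ and $(\uf,1/n)$. We fix a basis of $\wf$ consisting of weight vectors.

\begin{prop}\label{prop:transport}
Let $b,\tau_1>0$ and $\beta>b+c\tau_1$. Suppose that for every $\tau\in(0,\tau_1]$ and every basis vector $Y_0$ of $\wf$, the density $\varrho_\tau$ is $\beta$-stable along some $Y$ with $|Y-Y_0|\leq S^{-\tau}$. Then
\[
 \df(\varrho_{\tau_1},b+c\tau_1)\leq\df(\varrho,b).
\]
\end{prop}

Thus stability along $e$ prevents concentration from moving to coarser scales, and stability along $\uf$ drives it to finer scales. The reason lies in the following form of a standard expansion property; compare \cite{Shi}.

\begin{lemma}\label{lem:contract}
Let $1\leq k<n$, and let $w\in\bigwedge^k\gf$ be a decomposable unit vector. For $t>0$ one has
\[
 |a_{-t}w|\lesssim S^{-nct}+S^{Ct}\max_{Y_0}|Y_0w| ,
\]
where $Y_0$ runs over the basis of $\wf$ and $C$ depends only on $G$.
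\end{lemma}

\begin{proof}
Put $W=\bigwedge^k\gf$. The distance from $w$ to the space $W^\wf$ of invariants is $O(\max|Y_0w|)$. The $h$-weights on $W^e$ are nonnegative integers, which settles the case $c=0$.

Let $\wf=\uf$. A vector of weight zero in $W^\uf$ is annihilated by $\uf$ and by $e_-$. These generate a subalgebra containing the sum $\mathfrak m$ of the nontrivial $\mathfrak{sl}_2$-submodules of $\gf$. The centralizer of the triple normalizes $\mathfrak m$ and is complementary to it. So $\mathfrak m$ generates an ideal, which must be $\gf$. Hence $W^\uf$ is contained in the sum of $W^G$ and the positive weight spaces. This gives the asserted bound for $\dist(a_{-t}w,W^G)$. Since $\gf$ is simple, the closed cone of decomposable vectors meets $W^G$ only in zero. Thus $|a_{-t}w|\lesssim\dist(a_{-t}w,W^G)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:transport}]
We may assume that $X$ is heavy and $\df(\varrho,b)<\infty$. By \eqref{eq:lip} and \eqref{eq:translate}, all defects below are then finite. We use a maximum principle over shapes, with the penalty
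\[
 Q_b(E)=\sum_i(s_i(E)-b)^2 .
\]
It satisfies
\begin{equation}\label{eq:Qsub}
 Q_b(E\cap E')+Q_b(E+E')\leq Q_b(E)+Q_b(E').
\end{equation}
Indeed, $\sum_i(s_i(E)-\lambda)_+=s(E\cap B_\lambda)-n\lambda$. This function of $E$ satisfies the same inequality, by \eqref{eq:modular} and the inclusion of $(E\cap B_\lambda)+(E'\cap B_\lambda)$ in $(E+E')\cap2B_\lambda$. Integration over $\lambda>0$ gives the inequality for $\sum_is_i(E)^2$, and \eqref{eq:modular} takes care of the linear term.

Put $b_\tau=b+c\tau$. Fix $\omega>0$ with $3\omega<b$ and $b_{\tau_1}+\omega<\beta$. With $\Lambda=8n/\omega$ define
\[
 \Psi(\tau)=\sup_{E\in\Wc(b_\tau,\omega)}\bigl(\df(\varrho_\tau,E)-\Lambda Q_{b_\tau}(E)\bigr).
\]
By \eqref{eq:lip}, $\df(\varrho_\tau,b_\tau)\leq\Psi(\tau)\leq\df(\varrho_\tau,b_\tau)+n\omega$. Fix $\tau_0\in(0,\tau_1)$. We shall prove that for small $t>0$,
\begin{equation}\label{eq:step}
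 \Psi(\tau)\leq\Psi(\tau-t)+O(t^2)\qquad(\tau_0+t\leq\tau\leq\tau_1),
\end{equation}
uniformly in $\tau$. Summing over a fine subdivision gives $\Psi(\tau_1)\leq\Psi(\tau_0)$. Letting $\omega$ and $\tau_0$ tend to zero then proves the proposition.

To prove \eqref{eq:step}, choose $E\in\Wc(b_\tau,\omega)$ at which
\begin{equation}\label{eq:Phi}
 \Phi(E)=\df(\varrho_\tau,E)-\Lambda Q_{b_\tau}(E)+t^2s(E)^2
\end{equation}
is within $t^4$ of its supremum. Write $s_i=s_i(E)$. Comparison with the ball $B_{b_\tau}$ gives $\Lambda Q_{b_\tau}(E)\leq n\omega+O(t^2)$. Hence $|s_i-b_\tau|\leq\omega/2$ for small $t$.

\smallskip
\emph{Step 1: $E$ is almost invariant.}
Let $Y_0$ and $Y$ be as in the hypothesis. Choose a set $\Omega$, heavy for $\varrho_\tau$, with $\mu(\Omega[E])\preceq S^{-\gamma}$ and $\gamma\geq\df(\varrho_\tau,E)-t^4$. Put $J=\lceil4\varrho_\tau(X)/\varrho_\tau(\Omega)\rceil\preceq1$. For $1\leq j\leq J$ let
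\[
 u_j=\exp(jt_\Omega Y/J),\qquad\Omega_j=\Omega[B_\beta]u_j,\qquad E_j=\Ad(u_j^{-1})E .
\]
Then $s_i(E_j)=s_i$ and $\mu(\Omega_j[E_j])\leq\mu(\Omega[3E])\preceq S^{-\gamma}$. By \eqref{eq:stable}, the masses of the $\Omega_j$ sum to at least $2\varrho_\tau(X)$. So some $\Omega_j\cap\Omega_l$ with $j\ne l$ has mass at least $\varrho_\tau(X)/J^2$, and is heavy.

Put $\eta=s(E)-s(E_j+E_l)$. Lemma~\ref{lem:super}, \eqref{eq:Qsub} and \eqref{eq:modular} give
\[
 \Phi(E_j\cap E_l)+\Phi(E_j+E_l)\geq2\Phi(E)-2t^4+2t^2\eta^2 .
\]
The left side is at most $2\Phi(E)+2t^4$, so $\eta<2t$. By \eqref{eq:modular} there is a non-negligible real number $y$ with $|y|\leq1$ and
\begin{equation}\label{eq:almostinv}
 \Ad(\exp yY)E\subset S^{2t}E .
\end{equation}

\smallskip
\emph{Step 2: the effect of $a_{-t}$.}
Put $E'=\Ad(a_{-t})E$ and $d_k=\sum_{i\leq k}(s_i(E')-s_i)$. Then $d_k=O(t)$ and $d_n=0$. In particular $E'\in\Wc(b_{\tau-t},\omega)$ for small $t$. We claim that for a large constant $C_1$ and $t\leq\tau_0/C_1$,
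\begin{equation}\label{eq:gap}
 s_{k+1}-s_k\geq C_1t\quad\Longrightarrow\quad d_k\geq nct .
\end{equation}
Let $A$ be the positive operator mapping the unit ball onto the John ellipsoid of $E$. Let $Z_1,\dots,Z_n$ be an orthonormal eigenbasis, ordered by decreasing eigenvalues, and put $w=Z_1\wedge\dots\wedge Z_k$. By \eqref{eq:almostinv}, the $Z_j$-coordinate of $\Ad(\exp yY)Z_i$ is $\preceq S^{2t+s_i-s_j}$. Also $|Y-Y_0|\leq S^{-C_1t}$. Thus $u=\exp(yY_0)$ satisfies
\[
 |uw-\lambda w|\preceq S^{-(C_1-2)t}
\]
for a bounded scalar $\lambda$. On $\bigwedge^k\gf$ we have $(u-1)^N=0$ with $N=2^n$, so $|\lambda-1|^N\preceq S^{-(C_1-2)t}$. Now $yY_0=\log u$ is a polynomial in $u-1$ without constant term, and $y$ is not negligible. We obtain
\[
 |Y_0w|\preceq S^{-(C_1-2)t/N}.
\]
This holds for every basis vector $Y_0$. For $C_1$ large, Lemma~\ref{lem:contract} gives $|a_{-t}w|\preceq S^{-nct}$. The vector $w$ belongs to the top eigenvalue of $\bigwedge^kA$, and the order of every other eigenvalue is smaller by at least $C_1t$. Therefore
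\[
 \bigl\|{\textstyle\bigwedge^k}(\Ad(a_{-t})A)\bigr\|\preceq S^{-nct}\bigl\|{\textstyle\bigwedge^k}A\bigr\|
\]
for $C_1$ large. This is \eqref{eq:gap}.

\smallskip
\emph{Step 3: the longest axis.}
Suppose that $c>0$. We claim that $s_1\leq b_\tau+O(t)$. If $s_1>b_\tau$, enlarge $E$ by Lemma~\ref{lem:enlarge}. The first exponent becomes $b_\tau$, and the $i$-th exponent stays in $[b_\tau,s_i]$. So the penalty $Q_{b_\tau}$ drops by at least $(s_1-b_\tau)^2$, while the defect does not drop. By the choice of $E$ we get $(s_1-b_\tau)^2=O(t^2)$.

\smallskip
\emph{Step 4: conclusion.}
Expanding the squares and summing by parts gives
\[
 Q_{b_{\tau-t}}(E')-Q_{b_\tau}(E)
 =-2\sum_{k<n}d_k(s_{k+1}-s_k)+2ct\sum_i(s_i-b_\tau)+O(t^2).
\]
By \eqref{eq:gap}, the first term is at most $-2nct(s_n-s_1)+O(t^2)$. By Step 3, the second is at most $2nct(s_n-s_1)+O(t^2)$. Moreover $\df(\varrho_\tau,E)=\df(\varrho_{\tau-t},E')$ by \eqref{eq:translate}. Hence
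\[
 \Psi(\tau)\leq\df(\varrho_\tau,E)-\Lambda Q_{b_\tau}(E)+O(t^2)\leq\Psi(\tau-t)+O(t^2).\qedhere
\]
\end{proof}

\section{Localized vectors}\label{sec:loc}

We now turn to the densities $|v|^2$ with $v\in V^\infty$, and write $\df(v,b)=\df(|v|^2,b)$. The calculus we need is a small part of that of \cite{NV}, and we develop it directly.

We use two facts from \cite[\S3.4]{BGKKS}. For integers $k\geq0$, the norm $q_k$ is equivalent to the Sobolev norm formed with all derivatives along $\gf$ of order at most $k$. For every real $s$, the operators $\pi(g)$ are $q_s$-bounded, locally uniformly in $g$.

\subsection{Polynomial symbols}

Let $\kappa$ be the Killing form. For $\xi,Z\in\gf$ consider the operator $\nabla^\xi_Z=Z-i\kappa(\xi,Z)$ on $V^\infty$. For $\sigma>0$ let $\Lc(\xi,\sigma)$ be the space of $v\in V^\infty$ such that
\[
 \|\nabla^\xi_{Z_1}\cdots\nabla^\xi_{Z_k}v\|\preceq S^{k\sigma}
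 \qquad\text{for all fixed }k\geq0\text{ and }Z_1,\dots,Z_k\in\gf .
\]
These are the vectors of frequency $\xi$ with uncertainty $S^\sigma$. Directly from the definition,
\begin{equation}\label{eq:incl}
\begin{aligned}
 \Lc(\xi,\sigma)&\subset\Lc(\xi',\sigma')\qquad\text{if }\sigma\leq\sigma'\text{ and }|\xi-\xi'|\preceq S^{\sigma'},\\
 \pi(g)\Lc(\xi,\sigma)&\subset\Lc\bigl(\Ad(g)\xi,\ \sigma+\ord\|\Ad g^{-1}\|\bigr).
\end{aligned}
\end{equation}
A vector lies in $\Lc(0,\ell)$ if and only if $q_k(v)\preceq S^{k\ell}$ for all $k$. Since $\log q_k(v)$ is convex in $k$, it suffices that $\|v\|\preceq1$ and that $q_k(v)\preceq S^{A+k\ell}$ for one fixed $A$ and all $k$.

Let $P$ be a real polynomial on $\gf$ and $L>0$. Define $\Op_L(P)$ by replacing each linear function $\kappa(\cdot,Z)$ by $Z/(iL)$ and symmetrizing. This is a symmetric differential operator on $X$, and
\begin{equation}\label{eq:equiv}
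 \pi(g)^{-1}\Op_L(P)\pi(g)=\Op_L(P\circ\Ad g).
\end{equation}
We regard the differential $dP(\zeta)$ as an element of $\gf$ by means of $\kappa$.

\begin{lemma}\label{lem:symbols}
Let $\ord L=\ell>\e>0$, $|\zeta|\preceq1$ and $v\in\Lc(L\zeta,\ell-\e)$. Let $P,P'$ be fixed real polynomials.
\begin{enumerate}[(i)]
\item The vectors $\Op_L(P)v$ and $L\bigl(\Op_L(PP')-\Op_L(P)\Op_L(P')\bigr)v$ lie in $\Lc(L\zeta,\ell-\e)$.
\item $\|\Op_L(P)v-P(\zeta)v\|\preceq S^{-\e}$. If $P$ vanishes to order $k$ at $\zeta$, then $\|\Op_L(P)v\|\preceq S^{-k\e}$.
\item If $\deg P\leq k$ and $Y=dP(\zeta)$, then
\[
 \Bigl|\int(Yf)|v|^2d\mu\Bigr|\preceq\|L\Op_L(P)v\|\,\|f\|_\infty+S^{-\e}\|f\|_{C^k}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The operators $Z/L$ preserve $\Lc(L\zeta,\ell-\e)$, and each commutator produces a factor $1/L$. This gives (i). Symmetrization commutes with shifting the variables by scalars. So $\Op_L(P)$ is the symmetrized Taylor expansion of $P$ at $\zeta$ in the operators $\nabla_Z^{L\zeta}/(iL)$. This gives (ii).

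By symmetry,
\[
 |\langle[\Op_L(P),f]v,v\rangle|\leq2\|f\|_\infty\|v\|\,\|\Op_L(P)v\| .
\]
Use the coordinates $\kappa(\cdot,Z_j)$ attached to a basis of $\gf$. By the Leibniz rule, $iL[\Op_L(P),f]v$ differs from $\sum_j(Z_jf)\Op_L(\partial_jP)v$ by a function of norm $\preceq L^{-1}\|f\|_{C^k}$. Applying (ii) to the $\partial_jP$ proves (iii).
\end{proof}

If $P$ is invariant and homogeneous, then $\Op_L(P)$ acts on $V^\infty$ by a fixed multiple of $L^{-\deg P}$. For $P(\xi)=\kappa(\xi,\xi)$, part (iii) therefore gives
\begin{equation}\label{eq:casimir}
 \Bigl|\int(\zeta f)|v|^2d\mu\Bigr|\preceq S^{-\e}\|f\|_{C^2}\qquad\bigl(v\in\Lc(L\zeta,\ell-\e)\bigr).
\end{equation}

We also need to express that a system of such operators is large on a vector. We do this by solvability, since solvability is preserved by linear operations.

\begin{definition}
Let $F$ be a fixed finite-dimensional, graded, $G$-stable space of real polynomials, with basis $(P_j)$. Let $\theta>0$ and $\ord L=\ell$. A vector $v\in\Lc(\xi,\sigma)$ is \emph{$(F,\theta)$-elliptic at level $\ell$} if
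\begin{equation}\label{eq:elliptic}
 v=S^{-\theta}\sum_jL\Op_L(P_j)w_j+v_0
\end{equation}
with $w_j\in\Lc(\xi,\sigma)$ and $v_0$ negligible.
\end{definition}

The condition depends on $L$ only through $\ell$. By \eqref{eq:equiv}, it is preserved by $\pi(g)$ when $\|\Ad g\|\preceq1$.

\subsection{The wave packet transform}

Let $\sigma\geq\ell/2>0$ and put $\hbar=S^{-\sigma}$. For $\psi$ in a bounded subset of $C_c^\infty(\gf)$ define
\[
 W^\psi_\xi v=\int_\gf\psi(Y)\,e^{-i\hbar\kappa(\xi,Y)}\,\pi(\exp\hbar Y)v\,dY .
\]
This is the analogue of the transform of \cite{CF}. For a suitably normalized measure $d\xi$, the Euclidean Plancherel formula gives
\begin{equation}\label{eq:plancherel}
 \int_\gf|W_\xi^\psi v(x)|^2d\xi=\int_\gf|\psi(Y)|^2\,|v(x\exp\hbar Y)|^2\,dY .
\end{equation}
In particular,
\begin{equation}\label{eq:Wbounds}
 \sup_\xi\|W^\psi_\xi v\|\lesssim\|v\|,\qquad\int\|W^\psi_\xi v\|^2d\xi\lesssim\|v\|^2 .
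\end{equation}

The derivative of $Y\mapsto\pi(\exp\hbar Y)v$ in the direction $Z$ equals
\[
 \hbar Z\pi(\exp\hbar Y)v-\hbar^2\sum_jc_j(\hbar,Y)\,\pi(\exp\hbar Y)Z_jv
\]
with smooth functions $c_j$. Integration by parts gives
\begin{equation}\label{eq:W1}
 S^{-\sigma}\nabla_Z^\xi W^\psi_\xi v=-W_\xi^{\partial_Z\psi}v+\sum_jW_\xi^{c_j\psi}(\hbar^2Z_jv).
\end{equation}
The operators $\hbar^2Z_j$ preserve $\Lc(0,\ell)$, so we may iterate. It follows that
\begin{equation}\label{eq:cut}
 W^\psi_\xi\Lc(0,\ell)\subset\Lc(\xi,\sigma).
\end{equation}
Finally, let $(P_j)$ be a basis of $F$. By \eqref{eq:equiv} there are bounded test functions $\psi_{jk},\psi'_{jk}$, independent of $\xi$, with
\begin{equation}\label{eq:W2}
\begin{aligned}
 W^\psi_\xi\Op_L(P_j)&=\sum_k\Op_L(P_k)W_\xi^{\psi_{jk}},\\
 \Op_L(P_j)W_\xi^\psi&=\sum_kW_\xi^{\psi'_{jk}}\Op_L(P_k).
\end{aligned}
\end{equation}

\begin{lemma}[Refinement]\label{lem:refine}
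Let $v\in\Lc(\xi_0,\sigma_0)$, where $|\xi_0|\preceq S^\ell$ and $\ell/2\leq\sigma_0\leq\ell$. Suppose that $v$ has one of the following properties.
\begin{enumerate}[(a)]
\item $\int f|v|^2d\mu$ is not negligible, for a given $f$ with $\|f\|_\infty\leq1$ and $\|f\|_{C^1}\preceq S^{\ell/3}$.
\item $\df(v,b)>\gamma$, for given $\gamma\geq0$ and $0<b\leq\ell/3$.
\end{enumerate}
Then the same property holds for some unit vector $v'\in\Lc(\xi,\ell/2)$ with $|\xi-\xi_0|\preceq S^{\sigma_0}$. If $v$ is $(F,\theta)$-elliptic at level $\ell$, then $v'$ can be chosen to be so too.
\end{lemma}

\begin{proof}
Assume (a). Take $\sigma=\ell/2$ and a fixed $\psi$ with $\int|\psi|^2=1$. Put $v_\xi=W_\xi^\psi v$. The measure $d\nu=\|v_\xi\|^2d\xi$ has mass $\|v\|^2$. By \eqref{eq:plancherel}, $\iint f|v_\xi|^2d\mu\,d\xi$ differs negligibly from $\int f|v|^2d\mu$. So there is a non-negligible $\lambda$ for which the set
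\[
 \Xi=\Bigl\{\xi:\ \Bigl|\int f|v_\xi|^2d\mu\Bigr|>\lambda\|v_\xi\|^2\Bigr\}
\]
has non-negligible $\nu$-measure. Given countably many families $(w_\xi)$ with $\int\|w_\xi\|^2d\xi\preceq1$, Lemma~\ref{lem:select} provides $\xi\in\Xi$ with $\|w_\xi\|\preceq\|v_\xi\|$ for each family. We put $v'=v_\xi/\|v_\xi\|$ and use the following families.

First take $S^{-k\ell/2}\nabla^\xi_{Z_1}\cdots\nabla^\xi_{Z_k}v_\xi$, with the $Z_j$ from a basis. These qualify by \eqref{eq:W1} and \eqref{eq:Wbounds}, and they give $v'\in\Lc(\xi,\ell/2)$.

Next take $S^{-\sigma_0}\nabla_Z^{\xi_0}v_\xi$. Moving $\nabla^{\xi_0}_Z$ past $\pi(\exp\hbar Y)$ produces only bounded multiples of the vectors $\hbar Z_jv$, of norm $\preceq S^{\ell/2}$. So these families qualify. Since $\nabla^{\xi_0}_Z-\nabla^\xi_Z=i\kappa(\xi-\xi_0,Z)$, they give $|\xi-\xi_0|\preceq S^{\sigma_0}$.

If $v$ is elliptic, apply $W^\psi_\xi$ to \eqref{eq:elliptic} and use \eqref{eq:W2}. Include the families $W_\xi^{\psi_{jk}}w_j$ with their normalized derivatives, and also $S^\e W_\xi^\psi v_0$ for a small $\e>0$. Then $v'$ is elliptic.

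Assume (b). Choose a heavy $\Omega$ with $\mu(\Omega[B_b])\preceq S^{-\gamma'}$ and $\gamma'>\gamma$. Apply case (a) to a function with $\mathbf 1_\Omega\leq f\leq\mathbf 1_{\Omega[B_b]}$. Then $\Omega[B_b]$ is heavy for $|v'|^2$, and $\mu(\Omega[B_b][B_b])\preceq S^{-\gamma'}$.
\end{proof}

\subsection{Packets and nilpotent orbits}

For each of the finitely many nonzero nilpotent orbits $\Oc\subset\gf$, fix a triple $(e,h,e_-)$ with $e\in\Oc$. The Slodowy slice $e+\gf^{e_-}$ has dimension $n-\dim\Oc$ and is transversal to every orbit that it meets \cite[\S7.4]{Slo}. It is contracted to $e$ by the maps
\begin{equation}\label{eq:kazhdan}
 \zeta\mapsto T^{-2}\Ad(\exp((\log T)h))\zeta\qquad(T\to\infty),
\end{equation}
which preserve every nilpotent orbit. If a nilpotent orbit meets the slice at a point other than $e$, the intersection therefore contains a curve. By transversality, such an orbit has dimension greater than $\dim\Oc$.

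\begin{definition}
A \emph{packet of type $\Oc$ and level $\ell>0$} is a unit vector in $\Lc(L(e+z),\ell/2)$, where $\ord L=\ell$ and $z\in\gf^{e_-}$ is negligible.
\end{definition}

By \eqref{eq:incl}, such a packet lies in $\Lc(Le,\ell-\e)$ for some $\e>0$.

\begin{lemma}[Normal position]\label{lem:normal}
Let $v\in\Lc(\xi,\ell/2)$ be a unit vector with $\ord|\xi|=\ell$. There is $g\in G$ with $\|\Ad g\|\preceq1$ such that $\pi(g)^{-1}v$ is a packet of level $\ell$. The closure of its type contains the ultralimit of $\xi/|\xi|$. If $\xi/L-e$ is negligible for some $L>0$ and the base point $e$ of $\Oc$, then the type can be taken to be $\Oc$.
\end{lemma}

\begin{proof}
The map $(g,z)\mapsto\Ad(g)(e+z)$ is a submersion at $(1,0)$. This proves the last assertion.

In general put $\zeta=\xi/|\xi|$. By Lemma~\ref{lem:symbols}(ii), every homogeneous invariant of positive degree is negligible at $\zeta$. By the \L ojasiewicz inequality \cite[\S2.6]{BCR}, the distance from $\zeta$ to the nilpotent cone is negligible. Choose $\Oc$ of least dimension with $\dist(\zeta,\Oc)$ negligible, and a unit vector $\zeta_1\in\Oc$ with $\zeta-\zeta_1$ negligible. The boundary $\partial\Oc=\overline\Oc\setminus\Oc$ consists of orbits of smaller dimension. Hence $\dist(\zeta_1,\partial\Oc)$ is not negligible.

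The function $\zeta_1\mapsto\inf\{\|\Ad g\|:\Ad(g)e=\zeta_1\}$ is semialgebraic and locally bounded on $\Oc$. On unit vectors it is therefore $O(\dist(\zeta_1,\partial\Oc)^{-C})$ for some $C$. We obtain $g$ with $\|\Ad g^{\pm1}\|\preceq1$ for which $\Ad(g^{-1})\zeta-e$ is negligible. Now apply the case already treated.
\end{proof}

We close with the equations of $\Oc$. Let $I$ be the ideal of real polynomials that vanish on the complex orbit of $e$. It is $G$-stable and graded. The closure of the complex orbit is defined over $\R$ and is smooth at $e$. So the differentials $dP(e)$, $P\in I$, span $[\gf,e]^\perp=\gf^e$. Choose homogeneous $h$-weight vectors $R_j\in I$ whose differentials at $e$ form a basis of $\gf^e$. Fix $k_0\geq2$ bounding their degrees for all orbits, and put
\[
 F_\Oc=\{P\in I:\deg P\leq k_0\}.
\]
Near $e$, the submanifold $\Oc$ is defined by the equations $R_j=0$. By Taylor's formula, for each $k$ every $P\in F_\Oc$ can be written as
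\begin{equation}\label{eq:generators}
 P=\sum_jR_jC_j+P_0 ,
\end{equation}
where the $C_j$ are polynomials and $P_0$ vanishes to order $k$ at $e$.

Each $R_j$ is an eigenfunction of \eqref{eq:kazhdan}, and the eigenvalue can be read off from its linear term at $e$. We have $dR_j(e)\in\gf_{n_j}$ for some $n_j\geq0$, and the eigenvalue is $T^{-n_j-2}$. With \eqref{eq:equiv} this gives
\begin{equation}\label{eq:scaling}
 \pi(a_{-t})\,L\Op_L(R_j)\,\pi(a_t)=S^{-n_jt}\,L_t\Op_{L_t}(R_j),\qquad L_t=S^{-2t}L .
\end{equation}

\section{Equidistribution of mass}\label{sec:main}

We first reduce Theorem~\ref{thm:A} to a statement about packets. We then prove that statement by lowering the frequency.

\subsection{Reduction to packets}

\begin{prop}\label{prop:key}
There is $c_0>0$, depending only on $G$, such that every packet $v$ of level $\ell$ satisfies $\df(v,c_0\ell)=0$.
\end{prop}

We combine this with polynomial mixing. The representation $L^2_0(X)$ has a spectral gap \cite{Bek}. By \cite{Cow} and \cite[\S3]{KS}, there are $k\geq2$ and $0<c_1<1$ such that
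\begin{equation}\label{eq:mixing}
 \Bigl|\int f(xg)f(x)\,d\mu(x)\Bigr|\lesssim\|\Ad g\|^{-c_1}\|f\|_{C^k}^2
\end{equation}
for all real $f$ of mean zero.

\begin{proof}[Deduction of Theorem~\ref{thm:A}]
We may take $f$ real of mean zero. We first show that for some $\delta_1>0$,
\begin{equation}\label{eq:band}
 \Bigl|\int f|v|^2d\mu\Bigr|\lesssim S^{-\delta_1}\|f\|_{C^k}
\end{equation}
for all $S\geq1$ and all unit vectors $v$ with $D$-spectrum in $[S,4S]$. Otherwise there is a sequence of such data with $S\to\infty$ and $\|f\|_{C^k}=1$ for which $\int f|v|^2d\mu$ is not negligible.

We have $v\in\Lc(0,1)$. For an orthonormal basis $(Z_j)$ of $\kf$ we also have $v=-\sum_jZ_j(Z_j\Delta_K^{-1}v)$. So $v$ is $(F,1)$-elliptic at level $1$, where $F$ is the space of linear forms. Lemma~\ref{lem:refine} replaces $v$ by an elliptic unit vector in $\Lc(\xi,1/2)$ with $|\xi|\preceq S$. Ellipticity gives $1\preceq S^{-1}(|\xi|+S^{1/2})$, so $\ord|\xi|=1$. Now translate $v$ and $f$ by the element of Lemma~\ref{lem:normal}. We arrive at a packet $v$ of level $1$ and a function $f$ of mean zero, with $\|f\|_{C^k}\preceq1$ and $\int f|v|^2d\mu$ not negligible.

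Choose $\e>0$ with $v\in\Lc(Le,1-\e)$. For $R=S^\eta$ put
\[
 f_R(x)=\frac1R\int_0^Rf(x\exp te)\,dt .
\]
The translates in this integral have $C^2$-norm $\preceq R^C$ for a constant $C$. If $\eta>0$ is small, then \eqref{eq:casimir} shows that $\int(f_R-f)|v|^2d\mu$ is negligible. By \eqref{eq:mixing}, $\|f_R\|^2\preceq R^{-c_1}$.

Let $\Omega=\{|f_R|>2R^{-c_1/4}\}$. For small $\eta$ we have $|f_R|>R^{-c_1/4}$ on $\Omega[B_{c_0}]$. Hence $\mu(\Omega[B_{c_0}])\preceq R^{-c_1/2}$. By Proposition~\ref{prop:key}, $\Omega$ is not heavy. Thus $\int f_R|v|^2d\mu$ is negligible. This contradiction proves \eqref{eq:band}. After smoothing $f$ by convolution, we obtain \eqref{eq:band} with $\|f\|_{C^1}$ and a smaller exponent $\delta_2\in(0,1]$.

Let $T_f$ be multiplication by $f$, compressed to $\Hc$, and put $\Pi_j=\mathbf 1_{[2^j,2^{j+1})}(D)$. We claim that
\[
 \|\Pi_jT_f\Pi_i\|\lesssim2^{-\delta_2\max(i,j)}\|f\|_{C^1}.
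\]
For $|i-j|\leq1$ this follows from the band estimate, since $T_f$ is self-adjoint. Let $i\leq j-2$ and $A=\Pi_jT_f\Pi_i$. Then $\|D^2A-AD^2\|\geq(4^j-4^{j-1})\|A\|$. On the other hand,
\[
 [\Delta_K,f]=-\sum_l\bigl(Z_l\circ(Z_lf)+(Z_lf)\circ Z_l\bigr),
\]
so $\|D^2A-AD^2\|\lesssim2^j\|f\|_{C^1}$. This proves the claim. Summing over $i$ and $j$ gives $\|D^\delta T_fD^\delta\|\lesssim\|f\|_{C^1}$ for $0<\delta<\delta_2/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
By Theorem~\ref{thm:A}, the operator $T_f-\int f\,d\mu$ is compact for $f\in C_c^\infty(X)$. This gives (i).

For (ii) take a nonzero $f\in C_c^\infty(\Omega)$ with $0\leq f\leq1$. Then $T_f$ is a nonnegative Fredholm operator, and it suffices to prove that it is injective. Its kernel consists of the vectors vanishing on $\{f>0\}$. In particular, the vectors vanishing on any given nonempty open set form a finite-dimensional space. Suppose that $v\ne0$ lies in the kernel. Consider the vectors $\pi(\chi)v$, with $\chi\in C_c^\infty(G)$ supported in a small neighborhood of the identity. They vanish on a common open set, and so form a nonzero finite-dimensional $\gf$-submodule of $V^\infty$. Such a submodule is $G$-stable, which is impossible.
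\end{proof}

\subsection{Lowering the frequency}

Let $n_0\geq2$ bound the eigenvalues of $\ad h$ for all the chosen triples, and put $\alpha=1/(12n_0)$. Let $v\in\Lc(L(e+z),\ell/2)$ be a packet of type $\Oc$ and level $\ell$. Put
\[
 v_t=\pi(a_{-t})v,\qquad\ell_t=\ell-2t,\qquad z_t=S^{2t}\Ad(a_{-t})z .
\]
By \eqref{eq:incl},
\begin{equation}\label{eq:vt}
 v_t\in\Lc\bigl(L_t(e+z_t),\ \ell_t-\ell/3\bigr)\qquad(0\leq t\leq\alpha\ell).
\end{equation}
The weights on $\gf^{e_-}$ are nonpositive. So $\ord|z_t|$ is either identically $-\infty$, or piecewise linear in $t$ with slopes at least $2$. We define the \emph{exit time} $t^*\in(0,\infty]$ to be $\infty$ in the first case, and the solution of $\ord|z_{t^*}|=0$ in the second.

\begin{lemma}[Descent]\label{lem:descent}
Suppose that $0<b<\ell/6$ and $\df(v,b)>\gamma\geq0$. Then there is a packet $v'$ with $\df(v',b)>\gamma$ and the following properties.
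\begin{enumerate}[(i)]
\item If $t^*\leq\alpha\ell$, then the type of $v'$ has dimension greater than $\dim\Oc$, and its level lies in $[\ell/2,\ell]$.
\item If $t^*>\alpha\ell$, then $v'$ has type $\Oc$ and level $(1-2\alpha)\ell$. If moreover $v$ is $(F_\Oc,\theta)$-elliptic at its level, then so is $v'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t=\min(t^*,\alpha\ell)$. For $0<\tau\leq t$ we have $|z_{t-\tau}|\preceq S^{-2\tau}$. By \eqref{eq:vt} and \eqref{eq:casimir}, the density $|v_{t-\tau}|^2$ is $\ell/6$-stable along $e+z_{t-\tau}$. Apply Proposition~\ref{prop:transport} to $\varrho=|v_t|^2$ with $c=0$. It gives $\df(v_t,b)\geq\df(v,b)>\gamma$.

In case (i) we have $\ord|z_t|=0$. After a further translation by an element $g\in\exp(\R h)$ with $\|\Ad g\|\preceq1$, we may assume that $|z_t|=1$. Apply Lemmas~\ref{lem:refine} and~\ref{lem:normal} at level $\ell_t$. The closure of the resulting type contains the ultralimit of $e+z_t$. This is a point of the slice other than $e$, so the type has dimension greater than $\dim\Oc$.

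In case (ii), $z_t$ is negligible and the same two lemmas produce a packet of type $\Oc$. They preserve ellipticity, so it remains to show that $v_t$ is elliptic at level $\ell_t$. The vectors $w_j$ in \eqref{eq:elliptic} lie in $\Lc(Le,\ell-\e)$ for some $\e>0$. Use \eqref{eq:generators} with $k\e\geq\ell$. By Lemma~\ref{lem:symbols}(i) and (ii), we may rewrite \eqref{eq:elliptic} with only the polynomials $R_j$, at the cost of a further error of norm $\preceq S^{-\theta}$. Now apply \eqref{eq:scaling}, in which $n_j\geq0$.
\end{proof}

The next statement is the only place where we use \eqref{eq:Lr}. It takes the place of a nondivergence estimate.

\begin{cor}\label{cor:tight}
There is a constant $C_0$ such that $\df(v,b)\leq C_0b$ for all $b>0$ and all $v\in\Lc(\xi,\sigma)$ with $\sigma<\ord|\xi|<\infty$.
\end{cor}

\begin{proof}
Put $\ell=\ord|\xi|$, and suppose first that $\ell\leq6b$. By H\"older's inequality and \eqref{eq:Lr}, a heavy set $\Omega$ satisfies $1\preceq S^{12s_0b}\mu(\Omega)^{1-2/r}$. This gives the bound with $C_0=12s_0/(1-2/r)$.

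Now let $\ell>6b$, and suppose that $\df(v,b)>C_0b$. By Lemmas~\ref{lem:refine} and~\ref{lem:normal} we may take $v$ to be a packet. Apply Lemma~\ref{lem:descent} repeatedly. Case (i) occurs at most $n$ times, and case (ii) multiplies the level by $1-2\alpha$. After finitely many steps the level is at most $6b$, a contradiction.
\end{proof}

\subsection{Induction on the orbit}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
We use downward induction on the dimension of the type. Assume that the assertion holds, with a constant $c'\leq1/7$, for all types of dimension greater than $\dim\Oc$. This assumption is empty for the orbits of largest dimension. Let $v$ be a packet of type $\Oc$ and level $\ell$. Put
\[
 t_0=\alpha\ell,\qquad\theta=\frac{t_0}{8k_0n_0},\qquad b=\min\Bigl(\frac1n,\frac{c'}2\Bigr)\,\theta .
\]
Since $b/\ell$ is a positive constant, it suffices to show that $\df(v,b)=0$. If $t^*\leq t_0$, this follows from Lemma~\ref{lem:descent}(i) and the induction hypothesis. Assume from now on that $t^*>t_0$.

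\smallskip
\emph{Step 1: splitting the vector.}
Put $u=v_{2\theta}$, $L'=L_{2\theta}$ and $\ell'=\ell_{2\theta}$. We have $|z_{2\theta}|\preceq S^{-2(t_0-2\theta)}\leq S^{-t_0}$. So \eqref{eq:vt} gives $u\in\Lc(L'e,\ell'-t_0)$.

Choose a basis $(P_j)$ of $F_\Oc$ that is orthonormal for a $K$-invariant scalar product, and put
\[
 A_j=L'\Op_{L'}(P_j),\qquad\Theta=\sum_jA_j^2 .
\]
The operator $\Theta$ commutes with $K$. It acts on each $K$-isotypic space by a nonnegative Hermitian matrix. Write $u=u^-+u^+$, where $u^-$ is the component in the eigenspaces with eigenvalue at most $S^{2\theta}$. Since $\Theta$ commutes with $D$, both components lie in $\Lc(0,\ell')$. We have $\|A_ju^-\|\leq S^\theta$, and
\[
 u^+=S^{-\theta}\sum_jA_jw_j,\qquad w_j=S^\theta A_j\Theta^{-1}u^+ .
\]
Here $\sum_j\|w_j\|^2=S^{2\theta}\langle\Theta^{-1}u^+,u^+\rangle\leq1$, and $q_k(w_j)\preceq S^{\ell'+k\ell'}$ for all $k$. Hence $w_j\in\Lc(0,\ell')$.

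To restore the localization, take $\sigma=\ell'-t_0/2$ and a fixed $\psi$ of integral one. Put
\[
 u_1=W^\psi_{L'e}u^-,\qquad u_2=W^\psi_{L'e}u^+ .
\]
By \eqref{eq:cut}, both vectors lie in $\Lc(L'e,\ell'-t_0/2)$. By \eqref{eq:W2}, we have $\|A_ju_1\|\preceq S^\theta$, and $u_2$ is $(F_\Oc,\theta)$-elliptic at level $\ell'$. Moreover,
\[
 \|u-u_1-u_2\|\lesssim S^{-\sigma}\sum_j\|\nabla^{L'e}_{Z_j}u\|\preceq S^{-t_0/2}.
\]
As $v=\pi(a_{2\theta})u$, it is enough to prove that $\df(\pi(a_{2\theta})u_i,b)=0$ for $i=1,2$.

\smallskip
\emph{Step 2: stability.}
Let $0\leq\tau\leq2\theta$, and suppose that $\|f\|_{C^k}\preceq S^{k\theta}$ for all $k$. The function $f_\tau(x)=f(xa_{-\tau})$ satisfies
\[
 \|f_\tau\|_{C^{k_0}}\preceq S^{k_0(1+2n_0)\theta}\leq S^{t_0/2}.
\]
For $Y\in\gf_j$ we have
\[
 \int(Yf)\,|\pi(a_\tau)u_i|^2d\mu=S^{-j\tau}\int(Yf_\tau)\,|u_i|^2d\mu .
\]
By \eqref{eq:casimir}, the density $|\pi(a_\tau)u_2|^2$ is therefore $\theta$-stable along $e$.

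If $Y\in\uf\cap\gf_j$, then $j\geq1$ and $Y=dP(e)$ for some $P\in F_\Oc$. For $i=1$, Lemma~\ref{lem:symbols}(iii) shows that the last integral is $\preceq S^\theta$. Hence $|\pi(a_\tau)u_1|^2$ is $\theta$-stable along $\uf$ for $\theta\leq\tau\leq2\theta$.

\smallskip
\emph{Step 3: the first part.}
Apply Proposition~\ref{prop:transport} to $\varrho=|\pi(a_\theta)u_1|^2$ with $c=1/n$ and $\tau_1=\theta$. By \eqref{eq:incl}, Corollary~\ref{cor:tight} applies to $\pi(a_\theta)u_1$. For all small $b_1>0$ we obtain
\[
 \df(\pi(a_{2\theta})u_1,\ b_1+\theta/n)\leq\df(\pi(a_\theta)u_1,b_1)\leq C_0b_1 .
\]
Let $b_1\to0$. Since $b\leq\theta/n$, we conclude that $\df(\pi(a_{2\theta})u_1,b)=0$.

\smallskip
\emph{Step 4: the second part.}
Proposition~\ref{prop:transport} with $c=0$ gives $\df(\pi(a_{2\theta})u_2,b)\leq\df(u_2,b)$. Suppose that the right side is positive. Lemmas~\ref{lem:refine} and~\ref{lem:normal} then produce an $(F_\Oc,\theta)$-elliptic packet of type $\Oc$ with positive defect at $b$.

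Every $(F_\Oc,\theta)$-elliptic packet of type $\Oc$ has level greater than $\theta$. Indeed, the $P_j$ vanish at $e$, so the vectors $\Op_L(P_j)w_j$ in \eqref{eq:elliptic} are negligible, whereas a packet has norm one.

Since $\theta>6b$, we can apply Lemma~\ref{lem:descent} repeatedly. Case (ii) preserves the type and the ellipticity, and multiplies the level by $1-2\alpha$. It can therefore occur only finitely many times in succession. When case (i) occurs, we obtain a packet of level at least $\theta/2$, with positive defect at $b$, whose type has larger dimension. As $b\leq c'\theta/2$, this contradicts the induction hypothesis.
\end{proof}

\section{The pointwise Weyl law}\label{sec:weyl}

We return to ordinary asymptotic notation. Theorem~\ref{thm:A} controls the sums in Theorem~\ref{thm:C} after integration against a test function. To pass to a single point, we show that these sums vary slowly.

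\subsection{Counting the $K$-types}

Put $N(L)=\#\{j:\lambda_j\leq L\}$. By Vogan's theorem \cite[Proposition~4.6]{Vog}, $N(L)\asymp L^d$. We need the following standard refinement.

\begin{lemma}\label{lem:count}
There is $c_V>0$ with $N(L)=c_VL^d+O(L^{d-1})$.
\end{lemma}

\begin{proof}
Let $\gf=\kf\oplus\pf$ be the Cartan decomposition, and choose a $K$-stable good filtration of $V$. Let $U$ be a maximal unipotent subgroup of $K_\C$. The algebra $\operatorname{Sym}(\pf_\C)^U$ is finitely generated, and $(\operatorname{gr}V)^U$ is a finitely generated module over it \cite{Gro}. Present this module over a polynomial ring whose variables are weight vectors, and pass to leading monomials. The standard monomials form a finite disjoint union of translated coordinate orthants. So the highest weights of $V$, with multiplicity, form finitely many families
\[
 \nu_0+k_1\nu_1+\dots+k_l\nu_l\qquad(k\in\N_0^l)
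\]
with dominant weights $\nu_i$. By admissibility, $\sum k_i\nu_i\neq0$ for nonzero $k\in\R_{\geq0}^l$.

On each family, the eigenvalue of $D$ is $|\sum k_i\nu_i|+O(1)$. By Weyl's formula, the dimension of the $K$-type is a nonzero polynomial $p(k)$ with nonnegative coefficients. Comparing the sum with an integral over a dilated convex body, we find that the family contributes $cL^{l+\deg p}+O(L^{l+\deg p-1})$ with $c>0$. The largest exponent is $d$, by Vogan's theorem.
\end{proof}

\subsection{From averages to points}

Let $s>d/2$, and put $\eta_x=\sum_j\overline{\phi_j(x)}\,\phi_j$. This distribution vector represents evaluation at $x$, and $\eta_{xg}=\pi(g)^{-1}\eta_x$. As in \cite{BR}, the function
\[
 q_{-s}(\eta_x)^2=\sum_j\lambda_j^{-2s}|\phi_j(x)|^2
\]
has finite integral over $X$. It is thus finite at one point. It is then locally bounded, because $\pi(g)$ is locally bounded for $q_{-s}$.

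In what follows $x$ ranges over a compact set. Let $f\geq0$ have integral one and be supported within distance $\rho$ of $x$, with $\|f\|_{C^1}\lesssim\rho^{-n-1}$. We fix an exponent $\delta<1/2$ for which Theorem~\ref{thm:A} holds.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
(i) Put $N(L,x)=\sum_{\lambda_j\leq L}|\phi_j(x)|^2$. Then $N(L,x)\lesssim L^{2s}$. The matrix $(z_{kj})$ of an element $Z\in\gf$ is skew-Hermitian. Its entries vanish unless $|\lambda_j-\lambda_k|<C$, since tensoring with $\gf_\C$ shifts highest weights by a bounded amount. When we differentiate $N(L,x)$, the terms with $\lambda_j,\lambda_k\leq L$ cancel, and
\[
 ZN(L,x)=2\operatorname{Re}\sum_{\lambda_j\leq L<\lambda_k}z_{kj}\,\phi_k(x)\overline{\phi_j(x)} .
\]
The block of $(z_{kj})$ that occurs here has norm $O(L)$. Hence
\[
 |ZN(L,x)|\lesssim L\bigl(N(L+C,x)-N(L-C,x)\bigr).
\]
For $C\leq H\leq L$ let $\overline N(L,x)=H^{-1}\int_L^{L+H}N(t,x)\,dt$. Integrating the last estimate gives $|Z\overline N(L,x)|\lesssim L^{2s+1}/H$.

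Now apply Theorem~\ref{thm:A} to each $\phi_j$, and use Lemma~\ref{lem:count}. We obtain
\[
 \overline N(L,x)=c_VL^d+O\bigl(HL^{d-1}+\rho L^{2s+1}/H+\rho^{-n-1}L^{d-2\delta}\bigr).
\]
Put $\e=2\delta/(3n+4)$, and take $H=L^{1-\e}$, $\rho=L^{-3\e}$ and $2s=d+\e$. The error is then $O(L^{d-\e})$. Since $\overline N(L-H,x)\leq N(L,x)\leq\overline N(L,x)$, this proves (i).

(ii) For every $s\geq0$ and large $L$ we have
\begin{equation}\label{eq:smoothing}
 \|D^s\pi_L(\psi)D^s\|\lesssim_{\psi,s}L^{2s}.
\end{equation}
For even integers $s$ this follows by integration by parts, and the general case follows by interpolation. The sum in (ii) equals $J(x)=\langle\pi_L(\psi)\eta_x,\eta_x\rangle$. Replacing $x$ by $xg$ amounts to replacing $\psi$ by $\psi\circ\Ad(g^{-1})$. So the first derivatives of $J$ are $O(L^{2s})$ for every $s>d/2$.

On the other hand, $\int fJ\,d\mu=\tr(T_f\pi_L(\psi))$. Put $s'=(d-\delta)/2$. The operator $D^{-s'-\delta}$ is Hilbert--Schmidt. By Theorem~\ref{thm:A}, the trace norm of $D^{-s'}(T_f-1)D^{-s'}$ is therefore $O(\|f\|_{C^1})$. Together with \eqref{eq:smoothing} this gives
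\[
 J(x)=\tr\pi_L(\psi)+O\bigl(\rho L^{2s}+\rho^{-n-1}L^{d-\delta}\bigr).
\]
Put $\e=\delta/(2n+3)$, and take $\rho=L^{-2\e}$ and $2s=d+\e$. The error is $O(L^{d-\e})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Let $\lambda\asymp1+|\tau|$ be the eigenvalue of $D$ on $V[\tau]$. By the Cauchy--Schwarz inequality,
\[
 |v(x)|^2\leq\bigl(N(\lambda,x)-N(\lambda-1,x)\bigr)\|v\|^2 .
\]
By Theorem~\ref{thm:C}(i), the first factor is $O(\lambda^{d-\e})$ for some $\e>0$.
\end{proof}

\end{document}
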